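\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bW}{\mathbf W}
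\newcommand{\bd}{\mathbf d}
\newcommand{\bt}{\mathbf t}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\re}{Re}

\title{\bf Seiberg Duality Conjecture in All Genera\\ for Quivers with Arbitrary Critical Loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Seiberg Duality Conjecture in all genera for the gauged linear sigma model of an arbitrary quiver with quasi-homogeneous potential. The critical locus may be singular or nonreduced, the R-charges may be fractional, and broad and descendant insertions are allowed. The K\"ahler variables change by the predicted cluster transformation. We impose one sign condition on the phase at the mutated node, and show that it cannot be removed. The result follows from an identity between virtual cycles.
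\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Different gauged linear sigma models (GLSMs) often have the same curve counts. In crepant transformations and in the Landau--Ginzburg/Calabi--Yau correspondence, the two models share a gauge group and differ only in the stability condition. Seiberg duality \cite{HT,BPZ} changes the gauge group, the matter and the potential at once, by a quiver mutation. Ruan \cite{Ruan} formulated it as a mathematical conjecture.

Most known cases are identities of genus-zero $I$-functions. They cover Grassmannians \cite{BPZ,DW}, $A$-type quivers \cite{Zhang}, star-shaped quivers and the mutation class of $D_3$ \cite{HZ1}, and the PAX and PAXY models \cite{PSW}. In higher genus, He and Zhang \cite{HZ2} treated the mutation class of $A_n$, where the critical loci are smooth. For a general quiver the critical locus is singular, and the conjecture has to be read as a statement about GLSM invariants; see \cite[Section 1.1]{ZZ}. This paper proves that statement.

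\subsection{The Seiberg Duality Conjecture}
Let $\bQ=(Q_f\subset Q_0,Q_1,W)$ be a quiver with frozen nodes $Q_f$, potential $W$ and ranks $N_i$. Let $b_{ij}\ge0$ be the number of arrows $i\to j$, and put
\[
N_f(k)=\sum_j b_{kj}N_j,\qquad N_a(k)=\sum_i b_{ik}N_i .
\]
A phase $\theta=(\sigma_i)_{i\in Q_0\setminus Q_f}$ determines a quiver variety $X$ and a critical locus $\cZ=\Crit W\subset X$. Mutation at a gauge node $k$ gives a quiver $\bQ'$ with $N_k'=\max(N_f(k),N_a(k))-N_k$.

Reversing all arrows exchanges $N_f$ with $N_a$ and $\theta$ with $-\theta$, so we may take $\sigma_k>0$. The phase of $\bQ'$ proposed in \cite[Conjecture 1.2]{HZ1} is then
\begin{equation}\label{eq:phase}
\sigma_k'=-\sigma_k,\qquad \sigma_j'=\sigma_j+b_{kj}\sigma_k\quad(j\ne k).
\end{equation}

\begin{conjecture}[\cite{BPZ,Ruan,HZ1}]
In every genus, the generating functions of $(\bQ,\theta)$ and $(\bQ',\theta')$ agree after a cluster transformation of the K\"ahler variables.
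\end{conjecture}

With $\sigma_k>0$ one has to assume $N_f(k)\ge N_a(k)$, since otherwise $\cZ'$ can be empty while $\cZ$ is not (Example \ref{ex:sign}). The case $\sigma_k<0$, $N_f(k)\le N_a(k)$ is obtained by reversing the arrows.

\subsection{Main Theorem}
We make the assumptions under which GLSM invariants are defined:
\begin{itemize}
\item $W$ has degree $1$ for some grading $\rho:Q_1\to\mathbb Q$ (the R-charges);
\item the phases are generic;
\item $\cZ^S$ is compact, where $S$ is a possibly trivial torus of symmetries of $W$.
\end{itemize}
The state space $\cH$ is the $S$-equivariant vanishing cohomology of $W$, including twisted sectors. For $\alpha\in H^*(\overline M_{g,n})$ and $\bt_i\in\cH[z]$, Section \ref{sec:GLSM} defines the generating function $\langle\alpha;\bt_1,\dots,\bt_n\rangle^{\bQ}_g(q)$ of $0^+$-stable Landau--Ginzburg quasimaps. The variable $z$ stands for the $\psi$-class.

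At the node $k$, put
\[
E=\bigoplus_{a:k\to j}V_j,\quad F=\bigoplus_{b:i\to k}V_i,\quad
\rho_E=\sum_{a:k\to j}\rho(a)N_j,\quad \rho_F=\sum_{b:i\to k}\rho(b)N_i,
\]
where the $V_i$ are the tautological bundles. Let $\eta=c_1(E)-c_1(F)\in H^2_S(X)$, and define
\[
\begin{array}{lll}
f=1, & R(z)=1 & \text{if } N_f(k)\ge N_a(k)+2,\\[2pt]
f=1, & R(z)=e^{q_k/z} & \text{if } N_f(k)=N_a(k)+1,\\[2pt]
f=1+q_k,\quad & R(z)=(1+q_k)^{\eta/z}\quad & \text{if } N_f(k)=N_a(k).
\end{array}
\]

\begin{thm}\label{thm:main}
Let $k$ be a gauge node without a loop, with $\sigma_k>0$ and $N_f(k)\ge N_a(k)$. Then $\cZ\cong\cZ'$ as schemes. There are an isomorphism $\kappa:\cH\to\cH'$ and a root of unity $\epsilon$ such that, whenever $2g-2+n>0$,
\begin{equation}\label{eq:main}
\langle\alpha;\bt_1,\dots,\bt_n\rangle^{\bQ}_g(q)=
\epsilon^{g-1}\lambda^{2g-2+n}
\big\langle\alpha;\kappa[R\bt_1]_+,\dots,\kappa[R\bt_n]_+\big\rangle^{\bQ'}_g(q')
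\end{equation}
under the change of K\"ahler variables
\begin{equation}\label{eq:cluster}
q_k'=q_k^{-1},\qquad q_j'=q_j\,q_k^{b_{kj}}f^{\,b_{jk}-b_{kj}}\quad(j\ne k).
\end{equation}
Here $\lambda=q_k^{-\rho_E}f^{\,\rho_E+\rho_F-N_k'}$, the bracket $[\ ]_+$ discards negative powers of $z$, and powers of $f$ are expanded at $q_k=0$.
\end{thm}

For primary insertions $R$ drops out. Since $\alpha$ is arbitrary, \eqref{eq:main} is then an equality of classes on $\overline M_{g,n}$. The scalar $\lambda$ only rescales the insertions and the genus parameter.

For a star-shaped quiver with $\rho=0$, the substitution \eqref{eq:cluster} and the factor $\lambda^{-1}R=f^{N_k'}R$ are, up to signs of the $q_i$, those found for $I$-functions in \cite[Theorem 1.3]{HZ1}. When $\cZ$ is smooth, the isomorphism $\cZ\cong\cZ'$ also identifies the stable map theories, with a monomial change of variables. The factors $f$ and $R$ come from base points of quasimaps.

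\begin{cor}\label{cor:class}
Suppose that the vector $c=(N_f(i)-N_a(i))_i$ lies in the closure of the chamber of $\theta$. Given any finite sequence of mutations, $\theta$ can be chosen in its chamber so that Theorem \ref{thm:main}, or its version with reversed arrows, applies at every step.
\end{cor}

So in this situation the whole mutation class has a single all-genus theory. This covers every phase when $c=0$, and the positive phase when all $c_i\ge0$. The $D_3$ quiver of \cite[Theorem 1.4]{HZ1} is of the second kind.

\subsection{Ideas for the proof}
On a curve, the node $k$ of $\bQ$ gives a subsheaf of $E$, that is, a surjection $E\to\cQ$ onto a sheaf that may have torsion. The node $k$ of $\bQ'$ gives a generically surjective map from $E$ to a vector bundle. The two are related as ideal sheaves are related to stable pairs, and we compare them by wall-crossing.

Both moduli spaces map properly to a stack $\fD$ that remembers only the Pl\"ucker coordinates of $E\to\cQ$. Over $\fD$ we join them by a chain of moduli spaces, obtained by choosing a subspace of sections of $\cQ$. Localization on a master space gives a recursion along the chain. Each correction term is carried by a single extra point of the curve, and the corrections exponentiate. Integrating over the extra points produces $f$ and $R$.

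The idea that Seiberg-like duality is a wall-crossing is due to Hwang, Yi and Yoshida \cite{HYY}. Ohkawa and Yoshida \cite{OY} carried it out for the vortex partition functions of one gauge node. Our master spaces are a Grassmannian variant of Mochizuki's \cite{Moc}, in the form used by Nakajima and Yoshioka \cite{NY}.

\subsection{Outline}
Section \ref{sec:quiver} recalls mutation and identifies the critical loci. Section \ref{sec:GLSM} defines the invariants. Section \ref{sec:moduli} constructs the interpolating moduli spaces, and Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:class}. The properties of virtual classes that we use are proved in Appendix \ref{sec:app}.

\section{Quiver Varieties and Their Mutations}\label{sec:quiver}
\subsection{Quiver varieties}
Put $V_i=\C^{N_i}$, $V=\bigoplus_{a:i\to j}\Hom(V_i,V_j)$ and $G=\prod_{i\notin Q_f}GL(V_i)$. The potential is a finite linear combination of traces of cycles of $\rho$-degree $1$. The torus $S$ acts through the frozen nodes and by rescaling arrows, and it fixes each term of $W$. We allow $2$-cycles anywhere, and loops away from $k$.

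The phase $\theta$ corresponds to the line bundle $L_\theta=\bigotimes(\det V_i)^{-\sigma_i}$. Call a subrepresentation $U$ of a point of $V$ \emph{admissible} if it is zero at all frozen nodes, or is everything at all frozen nodes. In these two cases put, respectively,
\[
\theta(U)=\sum_{i\notin Q_f}\sigma_i\dim U_i,\qquad \theta(U)=\sum_{i\notin Q_f}\sigma_i(\dim U_i-N_i).
\]
By King's criterion \cite{King}, the point is semistable if and only if $\theta(U)\le0$ for all admissible $U$.

We call $\theta$ \emph{generic} if it avoids the hyperplanes $\sum\sigma_id_i=0$, where $d\neq 0$ is integral and $0\le d_i\le N_i$. The \emph{chambers} are the components of the complement. For generic $\theta$, semistable points are stable and $G$ acts freely on them, so $X=V^{ss}/G$ is smooth. We assume $X\ne\emptyset$.

\subsection{Quiver mutation}
From now on $k$ is as in Theorem \ref{thm:main}, and we write
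\[
r=N_k'=N_f(k)-N_k,\qquad \nu=N_f(k)-N_a(k)\ge0 .
\]
The arrows at $k$ form maps $x:V_k\to E$ and $y:F\to V_k$. Let $A_0$ denote all other arrows. Replacing each passage through $k$ by a new arrow, we write $W=W_0(A_0,xy)$.

\begin{dfn}[\cite{DWZ,BPZ}]
The \emph{unreduced mutation} has $V_k'=\C^r$, the arrows $A_0$ and
\[
x':E\to V_k',\qquad y':V_k'\to F,\qquad M:F\to E,
\]
and the potential $W'=W_0(A_0,M)+\tr(y'x'M)$. For $a:k\to j$ and $b:i\to k$, the corresponding components of $x'$, $y'$, $M$ have degrees $-\rho(a)$, $1-\rho(b)$, $\rho(a)+\rho(b)$.

Suppose that a graded, $G'\times S$-equivariant polynomial change of coordinates brings the potential to the form $W''+\tr(A_aA_b)$, where $a\ne b$ are arrows that do not occur in $W''$. A \emph{cancellation} deletes $a$ and $b$ and keeps the potential $W''$. A \emph{mutation} is the unreduced mutation followed by any number of cancellations.
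\end{dfn}

Thus a $2$-cycle that cannot be cancelled polynomially is kept.

Both operations have the following form. There is a smooth stack $\mathfrak N$ with a function $W_0$ and a transverse section $\xi$ of a vector bundle $P$, and one compares
\begin{equation}\label{eq:lagr}
\big(\{\xi=0\},\ W_0\big)\qquad\text{with}\qquad\big(\Tot P^\vee,\ W_0+\langle p,\xi\rangle\big).
\end{equation}
For a cancellation, $\xi=A_a$ and $p=A_b$. For the unreduced mutation, $\mathfrak N$ is the stack of $(A_0,M,x')$ with $x'$ surjective, $\xi=x'M$ and $p=y'$. Setting $V_k=\ker x'$ identifies $\{\xi=0\}$ with the stack of representations of $\bQ$ with $x$ injective.

In local coordinates $(v,\xi)$ on $\mathfrak N$ we can write $W_0(v,\xi)=W_0(v,0)+\langle\varphi,\xi\rangle$, so that
\begin{equation}\label{eq:normal}
W_0+\langle p,\xi\rangle=W_0(v,0)+\langle p+\varphi,\xi\rangle .
\end{equation}
Hence the projection identifies the two critical loci in \eqref{eq:lagr}.

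\begin{prop}\label{prop:crit}
This identification matches the semistable critical points. In particular $\cZ\cong\cZ'$.
\end{prop}

Statements of this kind are familiar for Jacobian algebras; compare \cite{Nagao,Mou}.

\begin{proof}
For a cancellation, critical points have $A_a=A_b=0$, and the claim is clear. Consider the unreduced mutation. King's criterion forces $x$ to be injective and $x'$ to be surjective, so all semistable points occur in \eqref{eq:lagr}.

Take two corresponding critical points. Since $\sigma_k>0>\sigma_k'$, it suffices to test subrepresentations with $U_k=V_k\cap E(U)$ on the first side, and with $U_k'=x'E(U)$ on the second. Here $E(U)\subset E$ and $F(U)\subset F$ are formed from the $U_j$, $j\neq k$.

On the first side, $(U_j)_{j\ne k}$ defines a subrepresentation exactly when it is preserved by $A_0$ and $M$. On the second side we also need $y'x'E(U)\subset F(U)$. This is automatic, because $y'x'=-\partial_MW_0$ is a linear combination of paths in $A_0$ and $M$. Finally, $\dim U_k+\dim U_k'=\dim E(U)$ and \eqref{eq:phase} give $\theta(U)=\theta'(U')$.
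\end{proof}

\begin{ex}\label{ex:sign}
Take one gauge node of rank $1$ with $N_f=1$, $N_a=3$, $W=0$ and $\sigma>0$. Then $\cZ=\C^3$, which has nonzero equivariant invariants. The mutation rule gives rank $2$ and $\sigma'<0$. A semistable point would contain a surjection $\C\to\C^2$, so $\cZ'=\emptyset$.
\end{ex}

\section{GLSM Invariants}\label{sec:GLSM}
Fix $m\geq 1$ with $m\rho$ integral. When $m=1$, no orbifolds occur below. All constructions are $S$-equivariant, and (co)homology has complex coefficients. Put $h=2g-2+n>0$.

\subsection{Landau--Ginzburg quasimaps}
A \emph{spin curve} is a balanced twisted prestable curve $C$ of genus $g$, with markings $\Sigma=\Sigma_1+\dots+\Sigma_n$ and an $m$-th root of $\omega:=\omega_C(\Sigma)$ on which the isotropy groups act faithfully. Its \emph{special points} are the nodes, the markings and the generic points. Universal curves are denoted by $\pi$.

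\begin{dfn}[\cite{FJR}]
A \emph{quasimap} consists of a spin curve, bundles $\cV_i$ of rank $N_i$, trivialized for $i\in Q_f$, and maps $A_a:\cV_i\to\cV_j\otimes\omega^{\rho(a)}$ that are $\theta$-stable at all special points. Its degree is $\beta=(-\deg\cV_i)_i$. It is \emph{stable} if, on every component of $C$,
\begin{equation}\label{eq:stab}
\deg\omega>0,\qquad\text{or}\qquad \deg\omega=0\ \text{ and }\ \deg L_\theta>0 .
\end{equation}
Let $Z_\beta$ be the stack of stable quasimaps with $dW(A)=0$.
\end{dfn}

This is the $0^+$ theory of \cite{FJR} with gauge group $G\times\mu_m$. On a component with $\deg\omega=0$ we have $\deg L_\theta\ge0$, with equality only if the quasimap is constant there \cite{CKM}. So stability depends only on the chamber of $\theta$.

\begin{thm}[{\cite[Section 5, in particular Theorem 5.4.1]{FJR}}]\label{thm:FJR}
Let $V_1\subset V$ be closed and invariant under $G$ and the grading. Stable quasimaps of degree $\beta$ with values in $V_1$ form a separated Deligne--Mumford stack of finite type. It is proper if $V_1^{ss}/G$ is projective.
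\end{thm}

\begin{lem}\label{lem:bound}
\begin{enumerate}[(a)]
\item There is a constant $c_0$ such that $\sum\sigma_i\beta_i\ge-c_0h$ for every quasimap with $\omega$ nef.
\item If $\cZ^S$ is compact, so is $Z_\beta^S$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Choose finitely many $\rho$-homogeneous invariant sections of a power $L_\theta^a$ with no common zero on $V^{ss}$. On each component of $C$ one of them gives a nonzero section of $L_\theta^a\otimes\omega^{b}$, where $b$ is its degree. Add the resulting inequalities.

(b) A homogeneous $G$-invariant polynomial of nonzero $S$-weight gives a section of a power of $\omega$. A power of this section descends to the stabilization of $C$, which has finitely many automorphisms. So the section vanishes if the quasimap is $S$-fixed. Let $V_1\subset\Crit W$ be the common zero set of all such polynomials. Then $V_1^{ss}/G$ is projective over an affine scheme on which $S$ acts trivially, and every nonempty fibre meets $\cZ^S$. Hence its image is finite, and $V_1^{ss}/G$ is projective. Apply Theorem \ref{thm:FJR}.
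\end{proof}

\subsection{The state space}
For a space $Y$ with a function $w$, write $Y_+=\{\re w\ge0\}$. Let $IX$ be the rigidified inertia stack of $[X/\mu_m]$, and let $I\cZ\subset IX$ be the critical locus of $W$. Define
\[
\cH=\varinjlim_{O} H^*_{O_+}(O),
\]
where $O$ runs over analytic neighbourhoods of $I\cZ$ in $IX$. Up to a shift, this is the cohomology of the complex of vanishing cycles. Equivariantly, the limit is taken on Borel approximations. The state space of \cite{FJR}, taken for $-W$, maps to $\cH$ by restriction.

In the situation \eqref{eq:lagr}, let $\varpi$ be the projection of $\Tot P^\vee|_{\xi=0}$ to $\{\xi=0\}$, and let $j$ be its inclusion into $\Tot P^\vee$. The inertia stacks are related in the same way, with $P$ replaced by its invariant part. We obtain a map of state spaces
\[
\kappa_0=j_*\varpi^* .
\]
It comes from a map of complexes of sheaves on $I\cZ$. In the coordinates \eqref{eq:normal}, this map is the product with the class of the subspace $\{\xi=0\}$, which generates the vanishing cohomology of the quadratic form $\langle p+\varphi,\xi\rangle$. So $\kappa_0$ is an isomorphism by the Thom--Sebastiani theorem.

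\subsection{Virtual classes}
Let $Y$ be a smooth Deligne--Mumford stack with a regular function $w$. An \emph{LG space} over $(Y,w)$ is a quasi-smooth derived stack $\bM$ with a map $\ev:\bM\to Y$ and a null-homotopy of $\ev^*w$. A \emph{chart} presents $\bM$ as the derived zero locus of a section $s$ of a bundle $\cE$ on a smooth stack $U$, and extends $\ev$ to a smooth map $U\to Y$.

Our charts are quotients of quasi-projective schemes by linearized group actions. We compute their (co)homology on finite-dimensional Borel approximations, which can be taken affine by Jouanolou's device. There the null-homotopy is represented by a cosection $\tau:\cE\to\OO$ with $\tau(s)=\ev^*w$. The restriction of $\tau$ to $\{s=0\}$ is canonical. The \emph{degeneracy locus} is
\[
Z(\bM)=\{s=0,\ \tau=0\},
\]
with its reduced structure. We shrink $\bM$ freely around $Z(\bM)$. We take virtual classes only when $\bM$ is Deligne--Mumford there.

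Choose a hermitian metric on $\cE$, and let $\tau^\dagger$ be the section dual to $\tau$. Since
\[
|s+\tau^\dagger|^2=|s|^2+|\tau|^2+2\re\ev^*w,
\]
the zero set of $s+\tau^\dagger$ in $U_+$ is $Z(\bM)$. For $\gamma\in H^*_{Y_+}(Y)$ define
\begin{equation}\label{eq:vir}
\Omega_\gamma=(s+\tau^\dagger)^*\Th(\cE)\cup\ev^*\gamma\in H^*_{Z(\bM)}(U),\qquad
[\bM]_\gamma=\Omega_\gamma\cap[U]\in H_*^{\BM}(Z(\bM)),
\end{equation}
where $\Th$ is the Thom class. It is enough for $\gamma$ to be defined near $\ev(Z(\bM))$. By convexity, $\Omega_\gamma$ is unchanged if we change the metric, or replace $\tau$ by another continuous cosection with the same restriction to $\{s=0\}$ and the same $\tau(s)$. It is also compatible with pulling back the chart.

Formula \eqref{eq:vir} is Witten's topological construction \cite{Wit}. We check in Appendix \ref{sec:app} that for $w=0$ and $\gamma=1$, as in narrow sectors, it is the cosection localized class of Kiem and Li \cite{KL1} used in \cite{FJR}. For $W=0$ it gives the quasimap invariants of \cite{CKM}. Other treatments of broad insertions are in \cite{KL2,FK,CZ}; we do not use or prove a comparison with them.

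\begin{prop}\label{prop:vir}
The class $[\bM]_\gamma$ has the following properties.
\begin{enumerate}[(a)]
\item It does not depend on the chart.
\item If $j:Y_1\to Y$ is a closed embedding of a smooth stack, then $[\bM]_{j_*\gamma}$ is the pushforward of $[\bM\times_YY_1]_\gamma$. If $w$ is pulled back along a smooth map $\varpi:Y\to Y_2$, then $[\bM]_{\varpi^*\gamma}$ equals $[\bM]_\gamma$ formed over $Y_2$.
\item Let $\bN$ be an LG space and $\mathbb P=[P^0\to P^1]$ a complex of bundles on a chart of $\bN$. Let $\xi$ be a section of $\mathbb P$ over $\bN$ whose derived zero locus $\bM$ is quasi-smooth. Give $\mathbf P=\Tot_{\bN}(\mathbb P^\vee[-1])$ the null-homotopy of $\bN$ plus the function $\langle p,\xi\rangle$ of degree $-1$. Then $Z(\mathbf P)\cong Z(\bM)$ and $[\mathbf P]_\gamma=(-1)^{\rk\mathbb P}[\bM]_\gamma$.
\item Let $\C^*$ act on $\bM$ and on a chart, preserving $\ev$ and the null-homotopy, and suppose that $Z(\bM)$ is separated. Let $\iota:\bM^{\mathrm{fix}}\to\bM$ be the derived fixed locus. After inverting the equivariant parameter,
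$[\bM]_\gamma=\iota_*\big([\bM^{\mathrm{fix}}]_\gamma/e(N^{\mathrm{vir}})\big)$.
\end{enumerate}
\end{prop}

Part (c) is a version of the $p$-field theorem of Chang and Li \cite{CL}.

\subsection{Generating functions}\label{sec:corr}
Let $\fB$ be the smooth stack of spin curves with bundles $\cV_i$, and put $\cV=\bigoplus_{a:i\to j}\cV_i^\vee\otimes\cV_j\otimes\omega^{\rho(a)}$. Stable quasimaps of degree $\beta$ form an open substack $\bM_\beta$ of the derived total space of $R\pi_*\cV$. It maps to $Y=(IX)^n$, which carries the function $w=\sum_i W_i$. The section $W(A)$ of $\omega$ has residue $\ev_i^*W$ at $\Sigma_i$. The residue theorem, that is, the trace $R\pi_*\omega_C\to\OO[-1]$, therefore gives a null-homotopy of $\ev^*w$.

On a bounded open part of $\fB$ where the curves are polarized, the usual Hilbert and Quot scheme constructions give a global quotient presentation (see \cite{AGOT} for twisted curves). Resolve $R\pi_*\cV$ there by bundles $[B^0\to B^1]$, so that restriction to the markings is represented by a surjection from $B^0$. Then an open part of $\Tot B^0$, with $\cE=B^1$, is a chart. We call such charts \emph{linear}. On $\{s=0\}$ the cosection is
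\[
B^1\twoheadrightarrow H^1(\cV(-\Sigma))\xrightarrow{\ dW\ }H^1(\omega_C)=\C .
\]
By Serre duality the degeneracy locus is $Z_\beta$.

For $\gamma_i\in\cH$, let $\gamma=\gamma_1\times\dots\times\gamma_n$, which is supported on $Y_+$. Put
\begin{equation}\label{eq:corr}
\langle\alpha;\gamma_1z^{a_1},\dots,\gamma_nz^{a_n}\rangle_g^{\bQ}(q)
=\sum_\beta e^{\pi\ii\phi(\beta)}q^\beta\int_{[\bM_\beta]_\gamma}\alpha\prod_i\psi_i^{a_i},
\qquad \phi(\beta)=\sum_i(N_f(i)-N_i)\beta_i .
\end{equation}
The $\psi$-classes are those of the coarse curve, and the integral is defined by $S$-localization, using Lemma \ref{lem:bound}(b). The factor $e^{\pi\ii\phi}$ is a choice of signs for the K\"ahler variables, of the kind made in \cite{BPZ}. By Lemma \ref{lem:bound}(a), $\beta_k$ is bounded below once the other $\beta_j$ are fixed.

\section{Interpolating Moduli Spaces}\label{sec:moduli}
In this section $\bQ'$ is the unreduced mutation, and no compactness is assumed. On a spin curve we put
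\[
E=\bigoplus_{a:k\to j}\cV_j\otimes\omega^{\rho(a)},\qquad F=\bigoplus_{b:i\to k}\cV_i\otimes\omega^{-\rho(b)} .
\]
Fix $g$, $n$ and $\beta$. Then
\begin{equation}\label{eq:deg}
\deg E=-\sum_jb_{kj}\beta_j+\rho_Eh,\qquad \deg F=-\sum_jb_{jk}\beta_j-\rho_Fh .
\end{equation}
Define $\beta'$ by $\beta_k'=-\beta_k-\deg E$ and $\beta_j'=\beta_j$ for $j\ne k$.

\subsection{Quasimaps with torsion}
Let $\bd=(d_1,\dots,d_l)$ be a possibly empty sequence of positive integers, with sum $|\bd|$. \emph{Light points} $\zeta_1,\dots,\zeta_l$ are smooth unmarked points of $C$. They may coincide with each other and with base points.

Let $\bM_{\beta,\bd}$ be the LG space of quasimaps for $\bQ$ of degree $\beta-|\bd|e_k$ with $l$ light points, where \eqref{eq:stab} is imposed on $L_\theta(\sigma_k\sum d_i\zeta_i)$. Forgetting a light point and contracting a constant bridge is the universal curve, as in \cite[Corollary 9.1.3]{AV}. So $\bM_{\beta,\bd}$ is an $l$-fold iterated universal curve over $\bM_{\beta-|\bd|e_k}$.

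Next let $\fB_\bd$ be the stack of spin curves with $l$ light points, bundles $\cV_j$ of degree $-\beta_j$ for $j\ne k$, and a coherent sheaf $\cQ$ of rank $r$ and degree $-\beta_k'-|\bd|$ that is locally free at nodes and markings. It is smooth, since $\operatorname{Ext}^2(\cQ,\cQ)=0$. Put
\[
\Lambda=(\det\cQ)\big(\textstyle\sum d_i\zeta_i\big),
\]
and form $L_{\theta'}$ with $\Lambda$ in place of $\det\cV_k'$. The fields
\[
A_0,\qquad M:F\to E,\qquad x':E\to\cQ,\qquad y':\cQ\to F\otimes\omega
\]
are parametrized by the total space of a perfect complex of amplitude $[0,1]$ on $\fB_\bd$. Let $\bW_\bd$ be the open part where the fields are $\theta'$-stable at the special points and $L_{\theta'}$ satisfies \eqref{eq:stab}. As in Section \ref{sec:corr}, the potential $W'$ makes $\bW_\bd$ an LG space, with linear charts on bounded open parts. By Serre duality its degeneracy locus is given by
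\begin{equation}\label{eq:critW}
\partial_{A_0}W_0=0,\qquad \partial_MW_0+y'x'=0,\qquad x'M=0,\qquad My'=0 .
\end{equation}

The locus in $\bW_\emptyset$ where $\cQ$ is locally free is the moduli space $\bM'_{\beta'}$ for $\bQ'$. Let $\bW^0_\bd\subset\bW_\bd$ be the open locus where $x'$ is surjective.

Fix $\gamma=\gamma_1\times\dots\times\gamma_n$, and put $\gamma'=\kappa_0\gamma_1\times\dots\times\kappa_0\gamma_n$. For an LG space $\bW$ carrying a sheaf $\cQ$ as above, write
\[
\{\bW\}=(-1)^{\chi(F^\vee\otimes\cQ(-\Sigma))}[\bW]_{\gamma'} .
\]

\begin{lem}\label{lem:end}
We have $Z(\bW^0_\bd)\cong Z(\bM_{\beta,\bd})$ and $\{\bW_\bd^0\}=[\bM_{\beta,\bd}]_\gamma$.
\end{lem}
\begin{proof}
Recall that $\gamma'=j_*\varpi^*\gamma$. By Proposition \ref{prop:vir}(b), we may impose $x'M=0$ at the markings and then work over $(IX)^n$ with the class $\gamma$. The degeneracy locus does not change, by \eqref{eq:critW}.

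Let $\bN$ parametrize the remaining data other than $y'$, with the null-homotopy given by $W_0$. On $\bN$, the map $\xi=x'M$ is a section of $\mathbb P=R\pi_*(F^\vee\otimes\cQ(-\Sigma))$. Serre duality gives $\mathbb P^\vee[-1]=\RHom_\pi(\cQ,F\otimes\omega)$, whose total space parametrizes $y'$. The term $\tr(y'\xi)$ is a section of $\omega_C$, and its contribution to the null-homotopy is the Serre pairing $\langle y',\xi\rangle$. So we are in the situation of Proposition \ref{prop:vir}(c).

It remains to identify the zero locus of $\xi$. Taking fibres and cones is an equivalence between surjections $x':E\to\cQ$ and maps $x:\cV_k\to E$ from a vector bundle that are injective at the special points. A null-homotopy of $x'M$ is a lift $y:F\to\cV_k$ of $M$. Thus the derived zero locus parametrizes $(A_0,x,y)$, with the null-homotopy given by $W_0(A_0,xy)=W$. The stability conditions agree on the degeneracy loci by Proposition \ref{prop:crit}, and because $L_{\theta'}$ and $L_\theta(\sigma_k\sum d_i\zeta_i)$ differ by a power of $\omega$.
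\end{proof}

\subsection{A common base}
\begin{dfn}
Let $\fD$ be the reduced stack of spin curves with bundles $\cV_j$ of degree $-\beta_j$ for $j\ne k$, fields $A_0$ and $M$, a line bundle $\Lambda$ of degree $-\beta_k'$, and a map $\delta:\bigwedge^rE\to\Lambda$, subject to these locally closed conditions:
\begin{enumerate}[(a)]
\item The open set $C^\circ=\{\delta\ne0\}$ contains the special points.
\item On $C^\circ$, the map $\delta$ satisfies the Pl\"ucker relations, so it defines a rank $r$ quotient $E\to\cQ^\circ$. The map $M$ takes values in the kernel of this quotient.
\item The resulting representation of $\bQ$ is critical on $C^\circ$ and stable at the special points.
\item $L_{\theta'}$ satisfies \eqref{eq:stab}.
\end{enumerate}
\end{dfn}

There is a map $\pr:Z(\bW_\bd)\to\fD$, in which $\delta$ is the composite $\bigwedge^rE\to\bigwedge^r\cQ\to\det\cQ\to\Lambda$.

\begin{lem}\label{lem:cover}
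The stack $\fD$ is covered by the images of finitely many $Z(\bW^0_\bd)$. In particular it is of finite type.
\end{lem}
\begin{proof}
Given a point of $\fD$, extend $\cQ^\circ$ to a locally free quotient $\cQ$ of $E$ on $C$. Then $\det\cQ=\Lambda(-D)$, where $D$ is the zero divisor of $\delta$. By continuity $M$ takes values in the kernel, and the representation is critical on all of $C$. Taking the points of $D$ as light points gives a preimage in $Z(\bM_{\beta,\bd})$ with $\bd=(1,\dots,1)$. Lemma \ref{lem:bound}(a) bounds $|\bd|$.
\end{proof}

\subsection{Framed moduli spaces and master spaces}
Let $L=(L_{\theta'}\otimes\omega^b)^a$, with $b\gg0$ and then $a$ large and divisible. By Lemma \ref{lem:cover}, we may assume that at every point of $\fD$ the bundle $L$ is ample and
\[
H^1(E\otimes L)=0,\qquad H^1\big(\Lambda\otimes L\otimes{\textstyle\bigwedge^{r-1}}E^\vee\big)=0 .
\]
Shrink each $\bW_\bd$ so that the same holds on it. The cokernel of $x'$ is torsion, so $H^1(\cQ\otimes L)=0$. We obtain vector bundles and a map
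\[
\Phi=\pi_*(\cQ\otimes L)\longrightarrow\Psi=\pi_*\big(\Lambda\otimes L\otimes{\textstyle\bigwedge^{r-1}}E^\vee\big),\qquad v\longmapsto v\wedge{\textstyle\bigwedge^{r-1}}x' ,
\]
with $\Psi=0$ if $r=0$. At each point, the kernel consists of the torsion sections. The bundles $L$ and $\Psi$ are defined over $\fD$.

We work over one connected component of $\fD$. Then $\rk\Phi=N-|\bd|$ for an integer $N$ that does not depend on $\bd$.

\begin{dfn}
The \emph{master space} $\widehat\bW^\ell_\bd$ is the open part of the Grassmann bundle $\Gr(\ell,\Phi\oplus\OO)$ over $\bW_\bd$ that consists of the subspaces $\cG$ such that
\begin{enumerate}[(i)]
\item $\cG\to\Psi\oplus\OO$ is injective on fibres;
\item $E\oplus(\cG\otimes L^{-1})\to\cQ$ is surjective.
\end{enumerate}
Define $\bW^\ell_\bd\subset\Gr(\ell,\Phi)$ by the same conditions.
\end{dfn}

For $\ell=0$ this is the space $\bW^0_\bd$ above. At the other end,
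\begin{equation}\label{eq:top}
\bW^N_\emptyset=\bM'_{\beta'} .
\end{equation}
Indeed, for $\cG=\Phi$ condition (i) says that $\cQ$ has no torsion. Condition (ii) is automatic, because $H^1(\operatorname{im}x'\otimes L)=0$.

\begin{prop}\label{prop:proper}
The maps $\pr$ from $Z(\widehat\bW^\ell_\bd)$ and from $Z(\bW^\ell_\bd)$ to $\fD$ are representable and proper.
\end{prop}
\begin{proof}
The second space is closed in the first. By (i), the first maps to the Grassmann bundle $\Gr(\ell,\Psi\oplus\OO)$ over $\fD$, so it suffices to treat this map. By (ii), $\cQ$ is a point of the relative Quot scheme \cite{OS} of $E\oplus(\cG\otimes L^{-1})$. Hence the map is representable and of finite type.

We check the valuative criterion. Let $\Delta$ be the spectrum of a discrete valuation ring. Take a $\Delta$-point of $\Gr(\ell,\Psi\oplus\OO)$, with curve $C\to\Delta$, and a lift over the generic point. The light points extend uniquely. They lie in $\{\delta=0\}$, so they avoid the nodes and markings. The quotient $\cQ$ has a unique flat extension to $C$.

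On $C^\circ$, the bundle $\cQ^\circ\otimes L$ is a subbundle of $\Lambda\otimes L\otimes\bigwedge^{r-1}E^\vee$. The sections given by $\cG\to\Psi$ lie in this subbundle over the generic point of $\Delta$, hence on all of $C^\circ$. So $\cQ^\circ$ is a flat quotient of $E\oplus(\cG\otimes L^{-1})$ that agrees generically with $\cQ$. Therefore $\cQ|_{C^\circ}=\cQ^\circ$. In particular, at the special points $\cQ$ is locally free and $x'$ is surjective.

On $C^\circ$ the equation $y'x'=-\partial_MW_0$ has a unique solution $y'$, by criticality. Thus $y'$ and the isomorphism $(\det\cQ)(\sum d_i\zeta_i)\cong\Lambda$ are defined away from finitely many regular points of the surface $C$. Their targets are locally free, so they extend uniquely. The equations \eqref{eq:critW} persist by flatness, and stability holds by Proposition \ref{prop:crit}. Finally, the composite $\cG\to\Phi\oplus\OO\to\Psi\oplus\OO$ is the given inclusion generically, hence everywhere. This gives (i).
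\end{proof}

\begin{cor}\label{cor:D}
The stack $\fD$ is separated and Deligne--Mumford, and so is each $Z(\widehat\bW^\ell_\bd)$. If $\cZ^S$ is compact, then $\fD^S$ is proper.
\end{cor}
\begin{proof}
Lemma \ref{lem:cover} gives a proper surjection $\pr:\widetilde\fD\to\fD$, where $\widetilde\fD$ is a finite disjoint union of stacks $Z(\bM_{\beta,\bd})$. These are separated by Theorem \ref{thm:FJR}. So the composite $\widetilde\fD\to\widetilde\fD\times\widetilde\fD\to\fD\times\fD$ is universally closed. It factors through the diagonal of $\fD$ by the surjection $\pr$, so this diagonal is universally closed. It is also separated and of finite type, hence proper. The stabilizers are affine, because the curves are polarized, so they are finite.

The claim for the master spaces follows from Proposition \ref{prop:proper}. By Borel's fixed point theorem $\widetilde\fD^S$ surjects onto $\fD^S$, and $\widetilde\fD^S$ is proper by Lemma \ref{lem:bound}(b).
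\end{proof}

\section{Proofs for Theorem \ref{thm:main} and Corollary \ref{cor:class}}\label{sec:proof}
We keep the notation of Section \ref{sec:moduli}. On the universal curve put $\hat\eta=c_1(E)-c_1(F)-r\,c_1(\omega)$, and for $d\ge1$ define
\begin{equation}\label{eq:mu}
\mu_d=\begin{cases}
(-1)^{(r+1)d}\,\hat\eta&\text{if }\nu=0,\\
(-1)^{r+1}&\text{if }\nu=d=1,\\
0&\text{if }\nu d\ge2 .
\end{cases}
\end{equation}
Write $\mu_\bd=\prod_i\zeta_i^*\mu_{d_i}$. Let $\Theta$ denote the relative tangent bundle of whichever Grassmann bundle is under discussion. Define linear maps $J_\ell:\C[t_1,t_2,\dots]\to H_*^\BM(\fD)$ by
\[
J_\ell(t_{d_1}\cdots t_{d_l})=\pr_*\big(\mu_\bd\, e(\Theta)\cap\{\bW^\ell_\bd\}\big).
\]
Give $t_d$ degree $d$. Then $J_\ell$ vanishes in degrees greater than $N-\ell$.

\subsection{The wall-crossing recursion}
\begin{prop}\label{prop:rec}
For $\ell\ge1$ and $t_\bd=t_{d_1}\cdots t_{d_l}$,
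\[
\ell\,J_\ell(t_\bd)=(N-|\bd|-\ell+1)\,J_{\ell-1}(t_\bd)+\sum_{d\ge1}J_{\ell-1}(t_\bd t_d).
\]
\end{prop}
\begin{proof}
Let $\C^*$ act on $\widehat\bW^\ell_\bd$ by scaling the summand $\OO$. We denote this summand by $\OO_u$, where $u$ is its equivariant first Chern class. For a bundle $B$ write $c^\circ(B)=c_{\rk B-1}(B)$. The group acts trivially on $\fD$, so by Proposition \ref{prop:proper} the class
\[
\pr_*\big(\mu_\bd\,c^\circ(\Theta)\cap\{\widehat\bW^\ell_\bd\}\big)
\]
is a polynomial in $u$. We compute it by Proposition \ref{prop:vir}(d) and set the coefficient of $u^{-1}$ equal to zero. On a fixed locus,
\begin{equation}\label{eq:cTheta}
\frac{c^\circ(\Theta)}{e(\Theta^{\mathrm{mov}})}=c^\circ(\Theta^{\mathrm{fix}})+e(\Theta^{\mathrm{fix}})\,\frac{c^\circ(\Theta^{\mathrm{mov}})}{e(\Theta^{\mathrm{mov}})} .
\end{equation}

\emph{Step 1: the fixed loci.} Since $\pr$ is representable, a fixed point carries a $\C^*$-action on $\cQ$ that fixes $x'$ and $y'$ and preserves $\cG\subset\Phi\oplus\OO_u$. By (i), $\cG=\cG_0\oplus\cG_1$, where $\cG_0$ has weight zero and $\cG_1$ is either zero or projects isomorphically to $\OO_u$. By (ii), $\cQ=\cQ_0\oplus\cT$, where $\cQ_0$ has weight zero and $\cT$ is a quotient of $\cG_1\otimes L^{-1}$.

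The image of $x'$ lies in $\cQ_0$, so $\cT$ vanishes at the special points. Hence
\[
\cT=\OO_D\otimes L^{-1}\otimes\OO_u
\]
for an effective divisor $D$ of some degree $d\ge0$, away from nodes and markings. Conditions (i) and (ii) reduce to the same conditions for $(\cQ_0,\cG_0)$. The fields of weight zero are the fields of $\cQ_0$, and $\Lambda=(\det\cQ_0)(D+\sum d_i\zeta_i)$. So, as LG spaces, the fixed loci are:
\begin{itemize}
\item $\bW^\ell_\bd$, where $\cG_1=0$;
\item $\bW^{\ell-1}_\bd$, where $\cG_1=\OO_u$ and $d=0$;
\item for each $d\ge1$, the space $\mathbf H_d$ defined like $\bW^{\ell-1}_{(\bd,d)}$, but with the last weighted point $d\zeta$ replaced by an arbitrary divisor $D$ of degree $d$.
\end{itemize}

\emph{Step 2: the first two loci.} Here $N^{\mathrm{vir}}=\Theta^{\mathrm{mov}}$. On the first locus this is $\cG^\vee\otimes\OO_u$, of weight $1$ and rank $\ell$. On the second it is $(\Phi/\cG_0)\otimes\OO_u^\vee$, of weight $-1$ and rank $N-|\bd|-\ell+1$. By \eqref{eq:cTheta}, their contributions to the coefficient of $u^{-1}$ are
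\[
\ell\,J_\ell(t_\bd)\qquad\text{and}\qquad-(N-|\bd|-\ell+1)\,J_{\ell-1}(t_\bd).
\]

\emph{Step 3: reduction to the small diagonal.} On $\mathbf H_d$ we have $\Theta^{\mathrm{fix}}=\Theta_0\oplus\pi_*\OO_D$, where $\Theta_0$ is the tangent bundle of the Grassmannian of $\cG_0$. The section $1$ of $\pi_*\OO_D$ vanishes nowhere, so $e(\pi_*\OO_D)=0$. Therefore \eqref{eq:cTheta} equals $e(\Theta_0)\,c_{d-1}(\pi_*\OO_D)$.

Let $\iota:\bW^{\ell-1}_{(\bd,d)}\to\mathbf H_d$ be the locus $D=d\zeta$. We claim that
\begin{equation}\label{eq:diag}
c_{d-1}(\pi_*\OO_D)\cap[\mathbf H_d]_{\gamma'}=\frac{(-1)^{d-1}}{d}\,\iota_*[\bW^{\ell-1}_{(\bd,d)}]_{\gamma'} .
\end{equation}
This is an analogue for curves of a formula of Lehn \cite{Lehn}. Take a chart $U$ of $\mathbf H_d$ that is open in a Grassmann bundle over a linear chart. It is smooth over the stack of spin curves with a divisor. Ordering the points of $D$ gives a finite flat cover of $U$ of degree $d!$, with diagonals $\Delta_{ij}$. On this cover $\pi_*\OO_D$ has a filtration with quotients $\OO(-\sum_{i<j}\Delta_{ij})$ for $j=1,\dots,d$. Its class $c_{d-1}$ is
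\[
\prod_{j=2}^d\Big(-\sum_{i<j}\Delta_{ij}\Big)=(-1)^{d-1}(d-1)!\,[\Delta_{12\dots d}] .
\]
Push forward to $U$, divide by $d!$ and cap with $\Omega_{\gamma'}$. The small diagonal is a chart of $\bW^{\ell-1}_{(\bd,d)}$, so we get \eqref{eq:diag}.

\emph{Step 4: the residue.} The part of the tangent complex of $\bW_\bd$ that involves $\cQ$ has class
\[
\RHom_\pi(E,\cQ)+\RHom_\pi(\cQ,F\otimes\omega)-\RHom_\pi(\cQ,\cQ).
\]
By Serre duality, its moving part on $\mathbf H_d$ is
\[
\RHom_\pi(E-\cQ_0,\cT)+\RHom_\pi(\cQ_0\otimes\omega^{-1}-F,\cT)^\vee .
\]
The Euler class of this is $(-1)^{(r-N_a(k))d}\,e(\RHom_\pi(K,\cT))$, where
\[
K=E-F-\cQ_0+\cQ_0\otimes\omega^{-1},\qquad \rk K=\nu,\qquad c_1(K)=\hat\eta .
\]
The sign in $\{\ \}$ changes by $(-1)^{N_a(k)d}$ when $\cQ$ is replaced by $\cQ_0$. So only $(-1)^{rd}$ remains.

On the locus $D=d\zeta$,
\[
\RHom_\pi(K,\cT)=\sum_{i=0}^{d-1}\zeta^*(K^\vee\otimes\omega^i\otimes L^{-1})\otimes\OO_u .
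\]
Its inverse Euler class is $u^{-\nu d}(1+O(u^{-1}))$. When $\nu=0$ it is $1+d\,\zeta^*\hat\eta/u+O(u^{-2})$. In all cases, its coefficient of $u^{-1}$ multiplied by $(-1)^{rd}(-1)^{d-1}/d$ equals $-\zeta^*\mu_d$. Hence $\mathbf H_d$ contributes $-J_{\ell-1}(t_\bd t_d)$. The contributions add up to zero, which is the claim.
\end{proof}

\subsection{The duality for virtual cycles}
The next theorem needs no compactness assumption.

\begin{thm}\label{thm:cycle}
In the $S$-equivariant Borel--Moore homology of $\fD$,
\[
\pr_*\{\bM'_{\beta'}\}=\sum_{l\ge0}\ \sum_{\bd=(d_1,\dots,d_l)}\frac1{l!\,d_1\cdots d_l}\,\pr_*\big(\mu_\bd\cap[\bM_{\beta,\bd}]_\gamma\big).
\]
\end{thm}
\begin{proof}
Let $\partial=\sum_d d\,t_d\,\partial/\partial t_d$ be the degree operator, and put $\Gamma=\exp(\sum_d t_d/d)$. Then $\Gamma\circ\partial\circ\Gamma^{-1}=\partial-\sum_d t_d$. So Proposition \ref{prop:rec} says
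\[
\ell\,J_\ell=J_{\ell-1}\circ\Gamma\circ(N-\ell+1-\partial)\circ\Gamma^{-1}.
\]
Iterating,
\[
J_N(1)=J_0\Big(\Gamma\cdot\frac{(1-\partial)(2-\partial)\cdots(N-\partial)}{N!}\,\Gamma^{-1}\Big).
\]
The operator in the middle fixes constants and kills the terms of degrees $1,\dots,N$. Since $J_0$ vanishes in degrees greater than $N$, we get $J_N(1)=J_0(\Gamma)$. Now apply \eqref{eq:top} and Lemma \ref{lem:end}.
\end{proof}

\subsection{Proof for Theorem \ref{thm:main}}
The isomorphism $\cZ\cong\cZ'$ is Proposition \ref{prop:crit}. We prove \eqref{eq:main}.

\emph{Step 1: signs.} Call a factor \emph{harmless} if it has the form $\epsilon^{g-1}\prod_i\epsilon_1(\ev_i)$, where $\epsilon$ is a root of unity and $\epsilon_1$ is a locally constant function on $I\cZ$ with values in roots of unity. It suffices to prove \eqref{eq:main} for $\kappa_0$ up to a harmless factor, since $\epsilon_1$ can be absorbed into $\kappa$.

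Let $P$ be a bundle built from the gauge bundles and powers of $\omega$. Riemann--Roch on twisted curves gives
\[
\chi(P(-\Sigma))=\deg P+(1-g)\rk P-\sum_i\big(\operatorname{age}_{\Sigma_i}P+\rk (P|_{\Sigma_i})^{\mathrm{inv}}\big).
\]
So $(-1)^{\chi(P(-\Sigma))}$ equals $e^{\pi\ii\deg P}$ up to a harmless factor. In particular $e^{2\pi\ii\beta_j}$ is harmless. So is $e^{\pi\ii ah}$ for any fixed rational $a$.

\emph{Step 2: cancellations.} Consider the cancellation of $a:i\to j$ and $b:j\to i$. The change of coordinates induces an isomorphism of LG spaces. Apply Proposition \ref{prop:vir}(b) and (c) as in Lemma \ref{lem:end}, now with $\xi=A_a$ and $p=A_b$. The two virtual classes differ by $(-1)^{\chi(P(-\Sigma))}$, where $P=\cV_i^\vee\otimes\cV_j\otimes\omega^{\rho(a)}$. Up to a harmless factor this is $e^{\pi\ii(N_j\beta_i+N_i\beta_j)}$, which is exactly the change of $e^{\pi\ii\phi}$. So cancellations preserve \eqref{eq:corr} up to a harmless factor, and we may take $\bQ'$ to be the unreduced mutation.

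For this quiver $N_f'(k)=N_a(k)$, and $N_f'(j)=N_f(j)+r(b_{jk}+b_{kj})$ for $j\ne k$. By \eqref{eq:deg},
\[
\phi'(\beta')-\phi(\beta)=N_a(k)\beta_k'+r\sum_jb_{jk}\beta_j+r\rho_Eh .
\]
On the other hand, $\deg(F^\vee\otimes\cV_k')=-N_a(k)\beta_k'+r\sum_jb_{jk}\beta_j+r\rho_Fh$. Hence, up to a harmless factor,
\begin{equation}\label{eq:signs}
e^{\pi\ii\phi(\beta)}\{\bM'_{\beta'}\}=e^{\pi\ii\phi'(\beta')}[\bM'_{\beta'}]_{\gamma'} .
\end{equation}

\emph{Step 3: integration over the light points.} The classes $\alpha$ and $\psi_i$ are defined on $\fD$. By Corollary \ref{cor:D} we may integrate them against both sides of Theorem \ref{thm:cycle}.

Let $\pi$ forget the last light point. The pullback of a linear chart along $\pi$ is again a linear chart, so by \eqref{eq:vir} we may integrate along the fibres of $\pi$. The classes $\alpha$, and $\zeta_i^*\hat\eta$ at the other light points, are pulled back by $\pi$. For $a\ge1$ we have the usual relation $\psi_i^a=\pi^*\psi_i^a+D_i\,\pi^*\psi_i^{a-1}$, where $D_i$ is the class of the $i$-th section of the coarse universal curve. The class $\hat\eta$ restricts to $\ev_i^*\eta$ on $\Sigma_i$, and its degree on a fibre is
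\[
\deg\hat\eta=\sum_j(b_{jk}-b_{kj})\beta_j+(\rho_E+\rho_F-r)h .
\]
This does not depend on $\beta_k$.

It follows that a light point with insertion $1$, respectively $\hat\eta$, acts on the correlators by the operator
\[
\mathsf D_1=\sum_i\big(\bt_i\mapsto[\bt_i/z]_+\big),\qquad\text{respectively}\qquad
\mathsf D_\eta=\deg\hat\eta+\sum_i\big(\bt_i\mapsto[\eta\,\bt_i/z]_+\big).
\]

\emph{Step 4: summation.} Fix $\beta_j$ for $j\ne k$. Let $\mathsf A(\bt)$ be the corresponding part of the left side of \eqref{eq:main}. Let $\mathsf B(\bt)$ be the same series with $\{\bM'_{\beta'}\}$ in place of $[\bM_\beta]_\gamma$. We have $\phi(\beta)-\phi(\beta-de_k)=rd$, which turns the sign $(-1)^{(r+1)d}$ in \eqref{eq:mu} into $(-1)^d$. So Theorem \ref{thm:cycle} gives
\[
\mathsf B=\begin{cases}
\mathsf A&\text{if }\nu\ge2,\\
\exp(-q_k\mathsf D_1)\,\mathsf A&\text{if }\nu=1,\\
\exp\big(\sum_{d\geq 1}\frac{(-q_k)^d}{d}\mathsf D_\eta\big)\mathsf A=(1+q_k)^{-\mathsf D_\eta}\mathsf A&\text{if }\nu=0 .
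\end{cases}
\]
Inverting the operator, in all three cases
\[
\mathsf A(\bt_1,\dots,\bt_n)=f^{\deg\hat\eta}\,\mathsf B([R\bt_1]_+,\dots,[R\bt_n]_+).
\]
By \eqref{eq:cluster} and \eqref{eq:deg}, $f^{\deg\hat\eta}q^\beta=\lambda^h(q')^{\beta'}$. Together with \eqref{eq:signs}, this proves \eqref{eq:main}. \qed

\begin{rem}
The only pairs outside the range of the theorem for which stable quasimaps exist are $(g,n)=(0,2)$ and $(1,0)$. There the proof, with $\alpha=1$, applies whenever some $\beta_j$ with $j\ne k$ is nonzero, because the light points can then all be forgotten. So \eqref{eq:main} holds in these two cases up to a series in $q_k$ alone.
\end{rem}

\subsection{Proof for Corollary \ref{cor:class}}
Suppose $c_k\ge0$. In the unreduced mutation, for $j\ne k$,
\[
N_f'(j)=N_f(j)+r(b_{jk}+b_{kj}),\qquad N_a'(j)=N_a(j)+rb_{jk}+(N_a(k)-N_k)b_{kj}.
\]
Hence $c_j'=c_j+b_{kj}c_k$, and clearly $c_k'=-c_k$. Cancellations do not change $c$. The case $c_k\le0$ is symmetric.

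So $c$ and $\theta$ transform by the same piecewise linear homeomorphism. Choose $\theta$ in its chamber, close to $c$, and generic for every quiver in the sequence. At each step, either $c_k=0$ or $\sigma_k$ has the sign of $c_k$. This is the required sign condition. \qed

\appendix
\section{Properties of the Virtual Class}\label{sec:app}
We prove Proposition \ref{prop:vir}. Write $Z=Z(\bM)$, and let $\bM^{\mathrm{cl}}$ be the classical truncation.

\subsection{Independence of the chart}
Let $\mathfrak C$ be the intrinsic normal cone of $\bM^{\mathrm{cl}}\to Y$. It lies in the vector bundle stack $\mathfrak E=h^1/h^0(\mathbb T_{\bM/Y})$. The null-homotopy is a map $\bM\to\{0\}$ over $w:Y\to\mathbb A^1$, so it induces a linear function $\bar\tau$ on $\mathfrak E$. In a chart, $\bar\tau$ is given by $\tau$.

On the deformation of $Y$ to $\mathfrak C$ \cite{Kresch}, with parameter $t$, the function $w/t$ is regular and restricts to $\bar\tau$ on $\mathfrak C$. Consider the composite
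\begin{equation}\label{eq:intrinsic}
H_*^\BM(Y_+)\longrightarrow H_*^\BM(\mathfrak C_+)\longrightarrow H_*^\BM(\mathfrak E_+)\cong H_*^\BM(\mathfrak E|_Z)\cong H_*^\BM(Z).
\end{equation}
Borel--Moore homology of Artin stacks is defined by smooth descent, as in \cite{Khan}. The first map is specialization in the family $\{t\in[0,\infty),\ \re(w/t)\ge0\}$. The second is pushforward. The next isomorphism holds because, away from $Z$, the fibres of $\mathfrak E_+$ are closed half-spaces, which have no Borel--Moore homology. The last is the Thom isomorphism.

The map \eqref{eq:intrinsic} uses no chart. We show that it sends the Poincar\'e dual of $\gamma$ to $[\bM]_\gamma$. Every step commutes with smooth pullback. So, given a chart, we may replace $Y$, $\mathfrak C$ and $\mathfrak E$ by $U$, the normal cone of $\bM^{\mathrm{cl}}$ in $U$, and $\cE|_{\bM^{\mathrm{cl}}}$.

On $\cE_+=\{v\in\cE:\re\tau(v)\ge0\}$, the map $v\mapsto v+\tau^\dagger$ vanishes only where $v=0$ and $\tau=0$. Let $\vartheta$ be the pullback of the Thom class by this map. Cap product with $\vartheta$ restricts to the Thom isomorphism on $\cE|_Z$, so it is the composite of the last two isomorphisms in \eqref{eq:intrinsic}.

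The map $s/t$ sends the whole family $\{t\ge0,\ \re(w/t)\ge0\}$ into $\cE_+$, and the pullback of $\vartheta$ is supported on $Z\times[0,\infty)$. Cap product with it commutes with specialization. At $t=0$ we obtain \eqref{eq:intrinsic}, and at $t=1$ we obtain \eqref{eq:vir}. This proves (a).

If $w=0$, the cone lies in the kernel of $\tau$. Components over $Z$ are treated by the ordinary Gysin map. For any other component, after a blow-up $\tau$ surjects onto a line bundle $\OO(-D)$, and the component lies in the kernel bundle $\cK$. There $v+\tau^\dagger$ is the direct sum of the tautological section of $\cK$ and the complex conjugate of an equation of $D$. So $\vartheta$ acts as $-[D]\cdot0^!_{\cK}$, which is the definition of the localized Gysin map in \cite{KL1}.

\subsection{Change of the target}
If $U$ is a chart of $\bM$, then $U\times_YY_1$ is a chart of $\bM\times_YY_1$. The first claim of (b) follows from smooth base change and the projection formula. For the second, a chart over $Y$ is also a chart over $Y_2$.

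\subsection{Removal of the $p$-field}
Take an affine approximation of a chart $(U,\cE,s,\tau)$ of $\bN$, and let $\partial:P^0\to P^1$ be the differential. In the Koszul complex, $\xi$ is represented by a section $a$ of $P^0$ and a map $b:\cE\to P^1$ with $\partial a=b(s)$.

Since $\bM$ is quasi-smooth, the map $\varphi=(b,-\partial):\cE\oplus P^0\to P^1$ is surjective near $\bM$. Let $\cK$ be its kernel. Then $\bM$ has the chart
\[
\big(U,\ \cK,\ (s,a),\ \tau|_\cK\big),
\]
where $\tau$ is extended by zero on $P^0$. Up to the sign of $p$, the space $\mathbf P$ has the chart
\[
\big(\Tot (P^1)^\vee,\ \cE\oplus(P^0)^\vee,\ (s,\partial^\vee p),\ (\tau+b^\vee p,-a)\big).
\]
Its degeneracy locus is $\{(s,a)=0,\ \tau+\varphi^\vee p=0\}$, which projects isomorphically onto $Z(\bM)$.

Apply the conjugate-linear isomorphism $(P^0)^\vee\to P^0$, $v\mapsto-v^\dagger$. It multiplies the Thom class by $(-1)^{\rk P^0}$. It turns the section in \eqref{eq:vir} into the section
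\[
(s,a)+(\tau+\varphi^\vee p)^\dagger\qquad\text{of}\qquad\cE\oplus P^0=\cK\oplus\cK^\perp .
\]
The $\cK$-component is $(s,a)+(\tau|_\cK)^\dagger$, the section that defines $[\bM]_\gamma$. As a function of $p$, the $\cK^\perp$-component is a conjugate-affine isomorphism $(P^1)^\vee\to\cK^\perp$ on each fibre. So its Thom class cuts out a copy of $U$, with the sign $(-1)^{\rk P^1}$. This proves (c).

\subsection{Torus localization}
By the localization theorem on $Z$, we have $[\bM]_\gamma=\iota_*\Xi$ for a localized class $\Xi$ on the fixed locus of $Z$. Apply the Gysin restriction from $U$ to its smooth fixed locus $U^{\mathrm{fix}}$. The right side becomes $e(N_{U^{\mathrm{fix}}/U})\cap\Xi$, and the left side becomes $\Omega_\gamma\cap[U^{\mathrm{fix}}]$.

On $U^{\mathrm{fix}}$ the section $s$ lies in $\cE^{\mathrm{fix}}$. The restriction of $\tau$ to $\{s=0\}$ is invariant, so it vanishes on $\cE^{\mathrm{mov}}$. Hence we may replace $\tau$ by its component on $\cE^{\mathrm{fix}}$. Thom classes are multiplicative, so the left side is $e(\cE^{\mathrm{mov}})\cap[\bM^{\mathrm{fix}}]_\gamma$. Since $N^{\mathrm{vir}}=N_{U^{\mathrm{fix}}/U}-\cE^{\mathrm{mov}}$, this proves (d).

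\end{document}
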